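\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{conj}{Conjecture}
\renewcommand{\theconj}{\Alph{conj}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}

\title[Heights of rational points on quadratic twists]{A log-squared lower bound for the height of rational points on quadratic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G05, 11G10, 11G50, 11R11, 11R29}

\begin{document}

\begin{abstract}
Le Boudec has conjectured that, on almost every quadratic twist $E_d$ of an elliptic curve over $\Q$, all non-torsion rational points have canonical height at least $d^{1/2-\varepsilon}$. The lower bounds in the literature are constant multiples of $\log d$. We prove the lower bound $(\log d)^{2-\varepsilon}$ outside a set of logarithmic density zero, for every elliptic curve and in fact for every abelian variety over $\Q$. We obtain the same bound for the regulator of $\Q(\sqrt{d})$ and for the exponent of the class group of $\Q(\sqrt{-d})$.
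\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The lowest point on a quadratic twist}

Fix an elliptic curve $E : y^2 = x^3 + Ax + B$ over $\Q$. Its quadratic twists are the curves
\begin{equation*}
E_d : d y^2 = x^3 + A x + B,
\end{equation*}
where $d$ is squarefree. We take $d \geq 1$, which is no restriction since $E$ may be replaced by $E_{-1}$. Let $\log \eta_d(E)$ be the least canonical height of a point of infinite order in $E_d(\Q)$, with $\eta_d(E) = \infty$ if there is no such point. Given an abelian variety $\mathcal{A}$ over $\Q$ with a symmetric ample line bundle, we define $\eta_d(\mathcal{A})$ in the same way.

Smith \cite{Smi25} has shown that half of the twists of $E$, both signs of $d$ being allowed, have $2^\infty$-Selmer corank $0$ and that half have corank $1$. The same statement for the Mordell--Weil rank is given in the preprint \cite{Ope26}. We use neither result, but they lead to the next question: how large is the generator of a twist of rank one? The expected answer is \cite[Conjecture 1]{LB16}.

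\begin{conj}[Le Boudec]
\label{conjecture}
Fix $\varepsilon > 0$. The inequality $\log \eta_d(E) > d^{1/2-\varepsilon}$ holds for all squarefree $d$ outside a set of density zero.
\end{conj}

The Birch and Swinnerton-Dyer formula only gives access to the product of this height and the order of the Tate--Shafarevich group. The difficulty is to separate the two factors.

One always has $\eta_d(E) \gg d^{1/8}$, and Silverman \cite{Sil84} proved a polynomial bound of this kind for abelian varieties. Le Boudec \cite{LB16} obtained $\eta_d(E) > d^{1/4-\varepsilon}$ for almost all $d$, and reached the exponent $5/8 - \varepsilon$ for the congruent number curve. For that curve he later found a positive proportion of twists of positive rank with $\eta_d(E) > d^{0.845}$ \cite{LB18}. Petit \cite{Pet20} counted asymptotically the twists with $\eta_d(E) \leq d^{1/8+\alpha}$ for $\alpha < 1/120$. All these results concern points whose height is at most a constant times $\log d$.

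\subsection{The corresponding problems for quadratic fields}

Conjecture \ref{conjecture} is modelled on the expectation that the fundamental unit $\varepsilon_d$ of $\Q(\sqrt{d})$ usually satisfies $\log \varepsilon_d > d^{1/2-\varepsilon}$. Hooley \cite{Hoo84}, Fouvry and Jouve \cite{FJ13} and Reuss \cite{Reu12} proved that the fundamental solution of the Pell equation almost always exceeds $d^{\theta}$, for $\theta < 3/2$, $\theta < 7/4$ and $\theta < 3$ respectively. Very recently, Diao \cite{Dia26} went beyond every power of $d$ and showed that its logarithm is almost always
\begin{equation*}
\gg (\log d)^{3/2} (\log \log d)^{-1/2}.
\end{equation*}
His proof rests on the fact that a solution of the Pell equation gives a rational point very close to a parabola, a feature which has no evident counterpart for $E_d$.

For imaginary quadratic fields, the role of the regulator is played by the order of a fixed split prime in the class group. This order is a lower bound for the exponent of the class group. The exponent is $\gg \log d / \log \log d$ under the Generalized Riemann Hypothesis by \cite{BK72} and \cite{Wei73}, and for almost all $d$ by \cite{Pap95}.

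\subsection{Results}

We call a set $\mathcal{B}$ of positive integers \emph{negligible} if there is $\delta \in (0,1)$ such that, for all $X \geq 3$,
\begin{equation}
\label{negligible}
\sum_{\substack{d \in \mathcal{B} \\ X/R < d \leq X}} \frac1d \ll \frac{\log R}{(\log X)^{\delta}}, \qquad \text{where } R = \exp \big( (\log X)^{3/4} \big).
\end{equation}
The interval $(X^{1/2},X]$ is covered by $O((\log X)^{1/4})$ such windows, so \eqref{negligible} implies that
\begin{equation*}
\sum_{d \in \mathcal{B},\ d \leq X} \frac1d \ll (\log X)^{1-\delta}.
\end{equation*}
In particular, $\mathcal{B}$ has logarithmic density zero. It also follows that $\# (\mathcal{B} \cap [1,2^i]) = o(2^i)$ as $i$ tends to infinity in a set of integers of density one.

Our main result is the following.

\begin{theorem}
\label{twists}
Let $\mathcal{A}$ be an elliptic curve, or any abelian variety, over $\Q$, and fix $\varepsilon > 0$. For all squarefree $d \geq 1$ outside a negligible set,
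\begin{equation*}
\log \eta_d(\mathcal{A}) > (\log d)^{2-\varepsilon}.
\end{equation*}
\end{theorem}

Thus $\eta_d(\mathcal{A})$ is usually larger than every power of $d$. The proof also applies to the multiplicative group, and then gives two results on quadratic fields.

\begin{theorem}
\label{real}
Fix $\varepsilon > 0$. For all squarefree $d > 1$ outside a negligible set,
\begin{equation*}
\log \varepsilon_d > (\log d)^{2-\varepsilon}.
\end{equation*}
\end{theorem}

\begin{theorem}
\label{imaginary}
Fix $\varepsilon > 0$ and a prime $p$. The squarefree $d \geq 1$ such that $p$ splits in $\Q(\sqrt{-d})$ into primes whose classes have order at most $(\log d)^{2-\varepsilon}$ form a negligible set. Consequently, outside a set of logarithmic density zero, the class group of $\Q(\sqrt{-d})$ has exponent greater than $(\log d)^{2-\varepsilon}$.
\end{theorem}

These theorems are unconditional. They remain far from Conjecture \ref{conjecture}. Also, our notion of a small set differs from that of \cite{LB16} and \cite{Dia26}: a negligible set has small density at almost every scale, but need not have natural density zero. We average over the window $(X^{1-o(1)},X]$ in \eqref{negligible} because the proof compares twists of different sizes.

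\subsection{The method and its sources}

Suppose that many twists with $d \leq X$ have a point $P_d$ of height at most $H$. We find a product $q$ of $k$ small primes, with $2^k$ slightly less than $\log X$, such that for many $r$ the point $P_{ar}$ exists for $n \approx 2^k$ divisors $a$ of $q$. All these $r$ are multiples of one large prime $\ell$.

Divide the $n$ points $P_{ar}$ by $2^j$. Their Kummer cocycles behave like polynomials of degree less than $j$ on the set $\{0,1\}^k$ of divisors of $q$, so there is a threshold at $j = k/2$. Slightly below it, the resulting point of $\mathcal{A}^n$ has only $e^{o(n)}$ conjugates, and each is congruent to a torsion point modulo $\ell$. We construct a multilinear form $F$ vanishing to order $n/4$ at these torsion points. If $F$ does not vanish at our point, the product formula gives $H/4^j \gg \log \ell$, and so $H$ is nearly $(\log X)^2$.

The main step is to secure this non-vanishing. Slightly above the threshold, the conjugates contain a product set on which no non-zero multilinear form vanishes. We pass from one side of the threshold to the other by summing points over a cube of values of $r$ built from large auxiliary primes. The sum has few conjugates. On the other hand, we can reduce it modulo the auxiliary primes one at a time until a single term is left, and in this way it inherits the non-vanishing.

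Several ingredients come from elsewhere. That sums of cocycles over cubes of twists are highly divisible by $2$ is a basic principle of Smith's work on Selmer groups \cite{Smi17}, and a related divisibility of Heegner points appears in Tian's work \cite{Tia14}. We count cubes as in Erd\H{o}s's box theorem \cite{Erd64}. Ramified primes are already the source of Silverman's bound \cite{Sil84}. The construction of an auxiliary polynomial in many variables from Siegel's lemma and the law of large numbers is familiar from Roth's theorem \cite{Rot55}.

\section{Preliminaries}

\subsection{Heights and reduction}
\label{setting}

Let $\GG = \Gal(\Qb/\Q)$. For each place $p \leq \infty$ of $\Q$ we fix an extension $|\cdot|_p$ to $\Qb$ of the usual absolute value, and we write $\|\cdot\|_p$ for the associated supremum norm. Let $h$ be the absolute logarithmic Weil height, and let $\omega(a)$ be the number of prime factors of $a$. We treat two cases together.

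\begin{itemize}
\item In the \emph{abelian case}, $G$ is a non-zero abelian variety over $\Q$, embedded in $\mathbb{P}^N$ by a symmetric very ample line bundle. We set $M = G(\Qb)$, and $\hat h = h + O(1)$ is the N\'eron--Tate height.
\item In the \emph{toric case}, $G = \mathbb{G}_m$ is embedded in $\mathbb{P}^1$ by $x \mapsto (1:x)$, so that $N=1$, and $\hat h = h$. We fix a place $w$ of $\Q$, and $M$ is the group of algebraic numbers having absolute value $1$ at every place not above $w$.
\end{itemize}
The group $M$ is written additively unless we say otherwise. It is divisible, is stable under $\GG$ and contains all torsion points.

For a non-zero integer $a$, let $\psi_a(\sigma) = \sigma(\sqrt{a})/\sqrt{a}$. We fix a sign $\nu \in \{-1,1\}$, and for squarefree $d \geq 1$ we set $\chi_d = \psi_{\nu d}$ and
\begin{equation*}
M_d = \{ P \in M : \sigma P = \chi_d(\sigma) P \text{ for all } \sigma \in \GG \}.
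\end{equation*}
Let $m(d)$ be the least height $\hat h$ of a non-torsion point of $M_d$, or $\infty$ if there is none. The minimum is attained by Northcott's theorem. Implied constants may depend on the embedded group $G$, on $w$, and on the parameters $\varepsilon$ and $\kappa$ below.

Fix a finite set of primes $\Sigma$ containing $2$. In the toric case we require it to contain $w$ if $w$ is finite. In the abelian case we require the closure of $G$ in projective space to be an abelian scheme away from $\Sigma$. For $p \notin \Sigma$, we write $P \equiv Q \pmod p$ if $P, Q \in M$ have the same reduction with respect to $|\cdot|_p$. Reduction is a homomorphism on $M$. For all $i \geq 0$ and $P \in M$, it maps the $2^i$-division points of $P$ bijectively onto those of the reduction of $P$. The inertia group $I_p \subset \GG$ does not change reductions, and hence fixes the torsion points of $2$-power order.

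For each $p \notin \Sigma$, choose $\tau_p \in I_p$ with $\psi_p(\tau_p) = -1$. The maximal pro-$2$ quotient of $I_p$ is isomorphic to $\Z_2$, and $\tau_p$ generates it topologically. For squarefree $a$, we have $\psi_a(\tau_p) = -1$ if and only if $p \mid a$.

\subsection{Descent by powers of two}

Let $K_0 = \Q(G[2])$. We first choose generators for the Galois groups that will occur.

\begin{lemma}
\label{generators}
There is a finite set $\mathcal{T} \subset \GG$ with the following property. If $K/\Q$ is a finite Galois extension containing $K_0$ and $[K:K_0]$ is a power of $2$, then $\Gal(K/\Q)$ is generated by the images of $\mathcal{T}$ and of the $\tau_p$, $p \notin \Sigma$.
\end{lemma}

\begin{proof}
Let $K_1$ be the compositum of the quadratic extensions of $K_0$ which are unramified at all finite places not above $\Sigma$. It is a finite Galois extension of $\Q$. Let $\mathcal{T}$ be a finite set mapping onto $\Gal(K_1/\Q)$.

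Let $U \subset \Gal(K/\Q)$ be the subgroup generated by the given elements. It maps onto $\Gal(K_0/\Q)$. If $U$ is a proper subgroup, then $U_0 = U \cap \Gal(K/K_0)$ is a proper subgroup of the $2$-group $\Gal(K/K_0)$, so it fixes a quadratic extension $K' \subset K$ of $K_0$. For $p \notin \Sigma$, the image of $I_p$ lies in $\Gal(K/K_0)$ and is therefore generated by $\tau_p$. Conjugating by $U$, we see that $U_0$ contains an inertia group above each prime of $K_0$ dividing $p$. Hence $K' \subset K_1$. Some element of $\mathcal{T}$ then fixes $K_0$ but not $K'$, which is a contradiction.
\end{proof}

Fix a prime $\ell \notin \Sigma$ and an integer $J \geq 3$. Let $T = G[2^J]$, a free module over $\Z/2^J\Z$. For each squarefree multiple $d$ of $\ell$ with $m(d) < \infty$, choose a non-torsion point $Q_d \in M_d$ of height $m(d)$ and set $P_d = 2Q_d$. If $p \mid d$ and $p \notin \Sigma$, then
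\begin{equation}
\label{ramified}
P_d = Q_d - \tau_p Q_d \equiv 0 \pmod p.
\end{equation}
There is thus a unique $Y_d \in M$ with $2^J Y_d = P_d$ and $Y_d \equiv 0 \pmod \ell$. We define $c_d : \GG \to T$ by
\begin{equation}
\label{cocycle}
\sigma Y_d = \chi_d(\sigma) Y_d + c_d(\sigma).
\end{equation}

\begin{lemma}
\label{Kummer}
The maps $c_d$ have the following properties.
\begin{enumerate}
\item For all $\sigma \in \GG$, we have $\sigma Y_d \equiv c_d(\sigma) \pmod \ell$.
\item The map $c_d$ vanishes on $I_\ell$, and on $I_p$ for every $p \notin \Sigma$ not dividing $d$.
\item The image of $c_d$ is not contained in $4T$.
\item Given $\sigma \in \GG$ and finitely many integers $d$, there are $s_1, \dots, s_v \in \mathcal{T} \cup \{ \tau_p : p \notin \Sigma \}$ such that, for each of these $d$,
\begin{equation}
\label{word}
c_d(\sigma) = \sum_{i=1}^{v} \chi_d(s_{i+1} \cdots s_v) \, s_1 \cdots s_{i-1} \, c_d(s_i).
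\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is immediate. For $\tau \in I_\ell$ it gives $c_d(\tau) \equiv 0 \pmod \ell$. For $\tau \in I_p$ with $p \nmid d$, we have $c_d(\tau) = \tau Y_d - Y_d \equiv 0 \pmod p$. Since reduction is injective on $T$, this proves (2).

If $c_d$ took its values in $4T$, then $Y = 2^{J-2} Y_d$ would lie in $M_d$. As $4Y = 2Q_d$, we would have $0 < \hat h(Y) < m(d)$. This proves (3).

Lemma \ref{generators} applies to the field generated by $T$ and the finitely many $\sqrt{\nu d}$ and $Y_d$. On this field $\sigma$ agrees with a word $s_1 \cdots s_v$, in which no inverses are needed because the Galois group is finite. Now (4) follows by induction from the identity $c_d(s \rho) = \chi_d(\rho) c_d(s) + s\, c_d(\rho)$.
\end{proof}

\subsection{Geometry of numbers and counting estimates}

We need Siegel's lemma in the following form, which is a consequence of the relative version of the Bombieri--Vaaler theorem \cite[Theorem 2.9.19]{BG06}.

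\begin{lemma}
\label{Siegel}
Consider $n_1 \geq 1$ non-zero linear forms in $n_2$ variables over a number field of degree $D$, each with coefficient vector of projective height $h$ at most $h_0$. If $n_2 \geq 2 D n_1$, they have a common zero $\mathbf{x} \in \Z^{n_2} \setminus \{0\}$ with $\log \|\mathbf{x}\|_\infty \leq h_0 + \frac12 \log n_2$.
\end{lemma}

We also use two standard tail bounds (see \cite{Hoe63}). Let $\Xi$ be a sum of $n$ independent random variables, and let $\mathbb{E}\Xi$ be its mean. If each summand takes values in an interval of length at most $\beta$, Hoeffding's inequality states that, for $x \geq 0$,
\begin{equation}
\label{Hoeffding}
\mathbb{P}( \Xi - \mathbb{E}\Xi \geq x ) \leq \exp \big( - 2x^2/(n \beta^2) \big).
\end{equation}
If each summand takes values in $\{0,1\}$, Chernoff's inequality states that, for $0 < \kappa < 1$,
\begin{equation}
\label{Chernoff}
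\mathbb{P}( |\Xi - \mathbb{E}\Xi| \geq \kappa\, \mathbb{E}\Xi ) \leq 2 \exp ( - \kappa^2 \mathbb{E}\Xi / 3 ).
\end{equation}

Finally, let $f$ be a multiplicative function supported on squarefree integers, with $0 \leq f(p) \leq 2$ for all primes $p$. By \cite[Theorem 01]{HT88}, for $x \geq 2$ we have
\begin{equation}
\label{mean value}
\sum_{d \leq x} f(d) \ll \frac{x}{\log x} \exp \Big( \sum_{p \leq x} \frac{f(p)}{p} \Big).
\end{equation}

\section{A lower bound in structured families of twists}

This section contains the Diophantine part of the argument.

\begin{proposition}
\label{main}
Fix $0 < \kappa < 1/100$. Let $k$ be sufficiently large and set $t = \lfloor 2 \kappa k \rfloor + 6$. Let $H$ and $z$ be real numbers with
\begin{equation*}
1 \leq H \leq 8^k, \qquad \log z \geq 2^{(1+3\kappa)k}.
\end{equation*}
Suppose that we are given
\begin{itemize}
\item a product $q$ of $k$ distinct primes not in $\Sigma$;
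\item a positive integer $d_0$ with $\omega(d_0) \leq 2k$, having a prime factor $\ell > z$;
\item a probability measure $\mu$ on a finite set of primes greater than $z$, giving mass at most $1/z$ to each prime;
\item a set $\mathcal{F}$ of $t$-tuples of these primes, with product measure $\mu^t(\mathcal{F}) \geq \exp(-2^k)$.
\end{itemize}
Assume that, for every $\bb = (b_1, \dots, b_t) \in \mathcal{F}$, the integer $d_0 q b_1 \cdots b_t$ is squarefree and at least $e^{-\kappa^2 k} 2^k$ divisors $a$ of $q$ satisfy $m(d_0 a b_1 \cdots b_t) \leq H$. Then
\begin{equation*}
H \geq 2^{(1-3\kappa)k} \log z.
\end{equation*}
\end{proposition}

Throughout the proof we write $d(a,\bb) = d_0 a b_1 \cdots b_t$ and
\begin{equation*}
j = \lfloor (1/2 - \kappa) k \rfloor, \qquad J = j + t - 1.
\end{equation*}
The points $Y_d$ and the maps $c_d$ are those attached to $\ell$ and $J$. Note that $\# T = 2^{O(k)}$ and $J - 3 \geq (1/2 + \kappa) k$. By \eqref{Hoeffding},
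\begin{equation}
\label{tails}
\# \{ u \mid q : \omega(u) < j \text{ or } \omega(u) > J-3 \} \leq 2 e^{-2 \kappa^2 k} 2^k.
\end{equation}
For $u \mid q$, let $x_u$ be the function on the divisors of $q$ which is $1$ on the multiples of $u$ and $0$ elsewhere. Thus $x_u = \prod_{p \mid u} x_p$, and the $x_u$ span the space of all $\mathbb{F}_2$-valued functions.

\subsection{Making the data independent of the auxiliary primes}

To each $d = d(a,\bb)$ with $m(d) \leq H$ we attach a linear map $\pi_d : \Qb^{N+1} \to \Qb^2$, given by an integer matrix with entries of size $2^{O(k)}$, which has two properties. Here points of $G$ are represented by vectors of homogeneous coordinates.
\begin{enumerate}
\item[(P1)] For every $\gamma \in T$, the first coordinate of $\pi_d(\gamma)$ is not zero.
\item[(P2)] For distinct $Y, Y' \in Y_d + T$, the vectors $\pi_d(Y)$ and $\pi_d(Y')$ are linearly independent.
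\end{enumerate}
In the toric case we take the identity. In the abelian case, the two conditions ask that a non-zero polynomial of degree $2^{O(k)}$ in the entries of the matrix should not vanish, so they can be met.

In the toric case we also set $\xi_d = \log |P_d|_w$. Then $|\xi_d| = 2h(P_d) \leq 4H$, and
\begin{equation}
\label{logs}
\log |\sigma Y_d|_w = 2^{-J} \chi_d(\sigma) \xi_d \qquad (\sigma \in \GG).
\end{equation}

The \emph{type} of $\bb \in \mathcal{F}$ consists of the set $S_0$ of $a \mid q$ with $m(d(a,\bb)) \leq H$ and, for each $a \in S_0$, of the following data for $d = d(a,\bb)$:
\begin{itemize}
\item the values $c_d(s)$ for $s \in \mathcal{T}$, and $c_d(\tau_p)$ for $p \mid d_0 q$, $p \notin \Sigma$;
\item the ordered list $c_d(\tau_{b_1}), \dots, c_d(\tau_{b_t})$;
\item the map $\pi_d$ and, in the toric case, the integer $\lfloor \xi_d \rfloor$.
\end{itemize}
There are $\exp(O(k^2))$ possibilities for each $a$. We may therefore replace $\mathcal{F}$ by a subset on which the type is constant and which satisfies
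\begin{equation}
\label{measure}
\mu^t(\mathcal{F}) \geq \exp ( - O(k^2 2^k) ).
\end{equation}
We denote the common values of $\pi_{d(a,\bb)}$ and $\lfloor \xi_{d(a,\bb)} \rfloor$ by $\pi_a$ and $\zeta_a$. Each of the $O(k)$ cocycle values in the first two items, viewed as a function of $a$, is an element of $T^{S_0}$ which does not depend on $\bb$. We call these elements the \emph{basic vectors}.

\subsection{A single division point has many conjugates}

\begin{lemma}
\label{many}
There is a set $S \subset S_0$ of cardinality
\begin{equation}
\label{size}
n \gg k^{-1} e^{-\kappa^2 k} 2^k,
\end{equation}
and there are points $\theta_a \in T$ of order $2$, for $a \in S$, with the following property. For every $\bb \in \mathcal{F}$ and every $U \subset S$, some $\sigma \in \GG$ fixing $T$ pointwise satisfies
\begin{equation*}
\sigma Y_{d(a,\bb)} = Y_{d(a,\bb)} + 1_U(a) \theta_a \qquad (a \in S).
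\end{equation*}
\end{lemma}

\begin{proof}
By parts (2), (3) and (4) of Lemma \ref{Kummer}, for each $a \in S_0$ some basic vector has its $a$-th coordinate outside $4T$. Hence there are a basic vector $(\gamma_a)$, an exponent $i \in \{0,1\}$ and a set $S_1 \subset S_0$ with $\# S_1 \gg \# S_0 / k$, such that $\gamma_a \in 2^i T \setminus 2^{i+1} T$ for all $a \in S_1$. The points $\theta_a = 2^{J-1-i} \gamma_a$, $a \in S_1$, have order $2$.

By \eqref{tails}, the functions $x_u$ with $\omega(u) \leq J-3$ span a subspace of $\mathbb{F}_2^{S_1}$ of dimension $n \geq \# S_1/2$. Choose $S \subset S_1$ of cardinality $n$ such that this subspace projects onto $\mathbb{F}_2^S$. Then \eqref{size} holds.

Fix $\bb \in \mathcal{F}$ and write $d = d(a,\bb)$. Let $\mathfrak{N}$ be the normal subgroup of $\GG$ fixing $T$ pointwise and fixing all square roots of integers. The map $\sigma \mapsto (c_d(\sigma))_{a \in S}$ is a homomorphism on $\mathfrak{N}$. Let $\Gamma \subset T^S$ be its image. For $\sigma \in \mathfrak{N}$ and $p \mid q$, the definition \eqref{cocycle} gives
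\begin{equation*}
c_d(\tau_p \sigma \tau_p^{-1}) = \chi_d(\tau_p) c_d(\sigma) = (1 - 2x_p(a)) c_d(\sigma).
\end{equation*}
So $\Gamma$ is stable under multiplication by each of the functions $2x_p$.

Let $s \in \GG$ be such that $c_d(s) = \gamma_a$ for all $a$. Since $\tau_\ell$ acts trivially on $T$, the commutator $s \tau_\ell s^{-1} \tau_\ell^{-1}$ lies in $\mathfrak{N}$. We have $\tau_\ell Y_d = - Y_d$ by Lemma \ref{Kummer}(2), and $s^{-1} Y_d = \chi_d(s) (Y_d - s^{-1} \gamma_a)$. It follows that
\begin{equation*}
s \tau_\ell s^{-1} \tau_\ell^{-1} Y_d = \chi_d(s)\, s (Y_d + s^{-1} \gamma_a) = Y_d + 2 \chi_d(s) \gamma_a.
\end{equation*}
Thus $\Gamma$ contains $(2 \chi_d(s) \gamma_a)_a$. If $\omega(u) \leq J-3$, we may multiply this vector by $2^{J-2-i} x_u$, and we find that $(x_u(a) \theta_a)_a \in \Gamma$. The lemma follows from the choice of $S$.
\end{proof}

\subsection{Sums over cubes have few reductions}

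A \emph{cube} is a list of $2t$ distinct primes $b_1, b_1', \dots, b_t, b_t'$ all of whose \emph{vertices}, that is, the $2^t$ elements of $\prod_i \{b_i, b_i'\}$, lie in $\mathcal{F}$. To a cube we attach the point $\mathbf{W} = (W_a) \in M^S$ given by
\begin{equation*}
W_a = \sum_{\bb \text{ vertex}} Y_{d(a,\bb)}.
\end{equation*}

\begin{lemma}
\label{few}
There is a subgroup $\Delta \subset T^S$ with $\log \# \Delta = o(n)$ as $k \to \infty$ such that, for every cube and every $\sigma \in \GG$, the point $\sigma \mathbf{W}$ is congruent modulo $\ell$ to an element of $\Delta$.
\end{lemma}

\begin{proof}
Let $\Delta$ be generated by the vectors
\begin{equation*}
\big( 2^{t-1+\omega(u)} x_u(a) \phi(\gamma_a) \big)_{a \in S},
\end{equation*}
where $u \mid q$, $\phi \in \End(T)$ and $(\gamma_a)$ is a basic vector. Such a vector is zero if $\omega(u) \geq j$, and the additive group $\End(T)$ has $O(1)$ generators. By \eqref{tails}, the group $\Delta$ is generated by $O(k e^{-2\kappa^2 k} 2^k)$ elements, each of order at most $2^J$. Hence \eqref{size} gives $\log \# \Delta \ll k^3 e^{-\kappa^2 k} n$.

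By Lemma \ref{Kummer}(1), we have $\sigma W_a \equiv \sum_{\bb} c_{d(a,\bb)}(\sigma) \pmod \ell$. In view of \eqref{word}, it is enough to show that $\Delta$ contains the vector with coordinates
\begin{equation}
\label{term}
\sum_{\bb \text{ vertex}} \chi_{d(a,\bb)}(\rho) \, \phi \big( c_{d(a,\bb)}(s) \big),
\end{equation}
for all $\rho \in \GG$, $\phi \in \End(T)$ and $s \in \mathcal{T} \cup \{ \tau_p : p \notin \Sigma \}$.

If $s \in \mathcal{T}$, or if $s = \tau_p$ with $p \mid d_0 q$, then $c_{d(a,\bb)}(s) = \gamma_a$ for a basic vector $(\gamma_a)$, and \eqref{term} equals
\begin{equation*}
\psi_{\nu d_0}(\rho) \, \psi_a(\rho) \prod_{i=1}^t \big( \psi_{b_i}(\rho) + \psi_{b_i'}(\rho) \big) \cdot \phi(\gamma_a).
\end{equation*}
If $s = \tau_p$ with $p \in \{b_i, b_i'\}$, then by Lemma \ref{Kummer}(2) only the vertices containing $p$ contribute. We get an expression of the same shape, with the $i$-th factor of the product replaced by $\psi_p(\rho)$. For any other $s$, the sum \eqref{term} is zero. So in all cases \eqref{term} is $2^{t-1} \psi_a(\rho) \phi(\gamma_a)$ multiplied by an integer independent of $a$. Finally,
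\begin{equation*}
\psi_a(\rho) = \prod_{p \mid q,\ \psi_p(\rho) = -1} (1 - 2x_p(a))
\end{equation*}
is an integral linear combination of the functions $2^{\omega(u)} x_u(a)$.
\end{proof}

\subsection{The auxiliary form}

In the abelian case, every subset of $S$ is called \emph{admissible}. In the toric case, $U \subset S$ is admissible if
\begin{equation}
\label{admissible}
\Big| \sum_{a \in S} \Big( 1_U(a) - \frac12 \Big) \psi_a(\sigma) \zeta_a \Big| \leq 5 H \sqrt{nk} \qquad \text{for all } \sigma \in \GG.
\end{equation}
There are at most $2^k$ sign vectors $(\psi_a(\sigma))_a$, and $|\zeta_a| \leq 5H$. By \eqref{Hoeffding}, the proportion of subsets which are not admissible is at most $2^{k+1} e^{-2k}$. So in both cases there are at least $2^{n-1}$ admissible sets.

We consider multilinear forms in $n$ vectors $\mathbf{v}_a = (v_{a,0}, v_{a,1})$ of the shape
\begin{equation*}
\Phi \big( (\mathbf{v}_a)_{a \in S} \big) = \sum_{U \text{ admissible}} f_U \prod_{a \in U} v_{a,1} \prod_{a \in S \setminus U} v_{a,0}.
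\end{equation*}
For vectors $\mathbf{y}_a \in \Qb^{N+1}$, we then set $F((\mathbf{y}_a)_a) = \Phi((\pi_a \mathbf{y}_a)_a)$.

\begin{lemma}
\label{auxiliary}
There are integers $f_U$, not all zero, with $|f_U| \leq \exp(O(nk))$ and with the following property. If $(\gamma_a) \in \Delta$, and if $\mathbf{y}_a$ is a coordinate vector of $\gamma_a$ for all $a$ outside a set $I \subset S$ with $\# I < n/4$, then $F((\mathbf{y}_a)_a) = 0$.
\end{lemma}

\begin{proof}
For each $(\gamma_a) \in \Delta$ and each $I \subset S$ with $\# I < n/4$, we require $\Phi$ to vanish when $\mathbf{v}_a = (0,1)$ for $a \in I$ and $\mathbf{v}_a = \pi_a(\gamma_a)$ for $a \notin I$. By (P1), the vectors $(0,1)$ and $\pi_a(\gamma_a)$ form a basis of $\Qb^2$. Hence these conditions imply the stated property, by multilinearity.

By \eqref{Hoeffding} and Lemma \ref{few}, we have imposed at most $2^n e^{-n/8 + o(n)}$ linear equations on at least $2^{n-1}$ unknowns. They are defined over $\Q(T)$, which has degree $2^{O(k)} = e^{o(n)}$. Torsion points have bounded Weil height, so $h(\pi_a(\gamma_a)) \ll k$ and each non-trivial equation has height $O(nk)$. We conclude by Lemma \ref{Siegel}.
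\end{proof}

We fix such a form. Note that it does not depend on the choice of a cube. If $\mathbf{Y} = (Y_a) \in M^S$ has coordinate vectors $\mathbf{y}_a$, we write $F(\mathbf{Y}) = 0$ to mean that $F((\mathbf{y}_a)_a) = 0$, and we set
\begin{equation*}
\| F(\mathbf{Y}) \|_p = \frac{|F((\mathbf{y}_a)_a)|_p}{\prod_{a} \| \mathbf{y}_a \|_p}.
\end{equation*}
This is at most $1$ if $p$ is finite, and at most $\exp(O(nk))$ if $p = \infty$. Let $\mathbb{E}_\sigma$ denote the average over Galois conjugates. If $F(\mathbf{Y}) \neq 0$, the product formula gives
\begin{equation}
\label{Liouville}
\sum_{p < \infty} \mathbb{E}_\sigma \log \frac1{\| F(\sigma \mathbf{Y}) \|_p} \leq \sum_{a \in S} h(Y_a) + O(nk),
\end{equation}
and every term on the left is non-negative.

\subsection{Non-vanishing}

\begin{lemma}
\label{nonzero}
There is a cube for which $F(\mathbf{W}) \neq 0$.
\end{lemma}

\begin{proof}
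Set
\begin{equation*}
\mathcal{Z} = \{ 2^J \mathbf{Y} : \mathbf{Y} \in M^S,\ F(\mathbf{Y}) = 0 \}, \qquad \mathbf{P}_\bb = (P_{d(a,\bb)})_{a \in S}.
\end{equation*}
We first show that $\mathbf{P}_\bb \notin \mathcal{Z}$ for every $\bb \in \mathcal{F}$. Otherwise $F$ would vanish at a point $(Y_a)$ with $Y_a \in Y_{d(a,\bb)} + T$. As $F$ has rational coefficients, Lemma \ref{many} shows that it would vanish on the whole of $\prod_a \{ Y_a, Y_a + \theta_a \}$. By (P2), the multilinear form $\Phi$ would then vanish on a product of bases of $\Qb^2$, and so would be zero.

Given a cube and $0 \leq i \leq t$, let $\mathbf{Z}_i$ be the sum of the points $\mathbf{P}_\bb$ over the vertices whose last $t-i$ entries are $b_{i+1}, \dots, b_t$. Then $\mathbf{Z}_0 \notin \mathcal{Z}$ and $\mathbf{Z}_t = 2^J \mathbf{W}$. For $i \geq 1$, the point $\mathbf{Z}_{i-1}$ does not depend on $b_i'$, and \eqref{ramified} gives
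\begin{equation}
\label{step}
\mathbf{Z}_i \equiv \mathbf{Z}_{i-1} \pmod{b_i'}.
\end{equation}

Let $\mathbf{Z}$ be one of these partial sums, and assume that $\mathbf{Z} \notin \mathcal{Z}$. Say that a prime $p \notin \Sigma$ is \emph{exceptional} for $\mathbf{Z}$ if $\mathbf{Z}$ is congruent modulo $p$ to a point of $\mathcal{Z}$. We claim that there are at most $\exp(O(nk))$ exceptional primes.

The point $\mathbf{Z}$ is defined over a field of degree at most $2^{k+2t+1}$. There are $(\# T)^n = \exp(O(nk))$ points $\mathbf{Y}$ with $2^J \mathbf{Y} = \mathbf{Z}$. Each of them has degree at most $D = \exp(O(nk))$, has components of height at most $2^{O(k)}$, and satisfies $F(\mathbf{Y}) \neq 0$. Suppose that $\mathbf{Z} \equiv 2^J \mathbf{Y}' \pmod p$ with $F(\mathbf{Y}') = 0$. Then one of the points $\mathbf{Y}$ is congruent to $\mathbf{Y}'$ modulo $p$. For this point $\| F(\mathbf{Y}) \|_p < 1$, and hence $\| F(\mathbf{Y}) \|_p \leq p^{-1/D}$. The prime $p$ thus contributes at least $D^{-2} \log p$ to the left side of \eqref{Liouville}. So each $\mathbf{Y}$ accounts for at most $\exp(O(nk))$ primes, and the claim follows.

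Now choose $b_1, b_1', \dots, b_t, b_t'$ independently at random according to $\mu$. Applying the Cauchy--Schwarz inequality once in each coordinate and using \eqref{measure}, we see that all $2^t$ vertices lie in $\mathcal{F}$ with probability at least
\begin{equation}
\label{cubes}
\mu^t(\mathcal{F})^{2^t} \geq \exp ( - O(k^2 2^{k+t}) ).
\end{equation}
Two of the primes coincide with probability at most $2t^2/z$. If the primes form a cube with $F(\mathbf{W}) = 0$, then $\mathbf{Z}_t \in \mathcal{Z}$, so there is an index $i$ with $\mathbf{Z}_{i-1} \notin \mathcal{Z}$ and $\mathbf{Z}_i \in \mathcal{Z}$. By \eqref{step}, the prime $b_i'$ is exceptional for $\mathbf{Z}_{i-1}$. For each $i$ we condition on the primes other than $b_i'$ and apply the claim. This shows that we obtain a cube with $F(\mathbf{W}) = 0$ with probability at most $t \exp(O(nk))/z$.

Since $n \leq 2^k$ and $k^2 2^{k+t} \ll k^2 2^{(1+2\kappa)k} = o(\log z)$, the sum of the last two probabilities is smaller than \eqref{cubes}.
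\end{proof}

\subsection{Proof of Proposition \ref{main}}

Take a cube given by Lemma \ref{nonzero}. We first prove that
\begin{equation}
\label{small}
\| F(\sigma \mathbf{W}) \|_\ell \leq \ell^{-n/8} \qquad (\sigma \in \GG).
\end{equation}
Let $K$ be the Galois extension of $\Q$ generated by $T$ and by the points $Y_d$ occurring in $\mathbf{W}$. By Lemma \ref{Kummer}(2), the group $I_\ell$ acts on $K$ through the character $\psi_\ell$. Hence $|K^\times|_\ell \subset \ell^{\Z/2}$. By Lemma \ref{few}, the point $\sigma \mathbf{W}$ is congruent modulo $\ell$ to some $(\gamma_a) \in \Delta$. We can therefore represent $\gamma_a$ and $\sigma W_a$ by vectors $\mathbf{g}_a$ and $\mathbf{g}_a + \mathbf{e}_a$ in $K^{N+1}$, with $\| \mathbf{g}_a \|_\ell = 1$ and $\| \mathbf{e}_a \|_\ell \leq \ell^{-1/2}$. Expand $F((\mathbf{g}_a + \mathbf{e}_a)_a)$ by multilinearity. The terms involving fewer than $n/4$ of the vectors $\mathbf{e}_a$ vanish by Lemma \ref{auxiliary}, and each of the others has absolute value at most $\ell^{-n/8}$. This proves \eqref{small}.

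In the abelian case $\hat h^{1/2}$ satisfies the triangle inequality, so
\begin{equation*}
\hat h(W_a) \leq 4^{t-J} \cdot 4H = 4^{2-j} H.
\end{equation*}
From \eqref{Liouville} and \eqref{small} we get $n \log \ell \ll 4^{-j} n H + nk$. As $\ell > z$ and $k = o(\log z)$, it follows that
\begin{equation}
\label{abelian bound}
H \gg 4^j \log z \gg 2^{(1-2\kappa)k} \log z.
\end{equation}

In the toric case we regard the $W_a$ as elements of $\Qb^\times$, and we consider the non-zero algebraic number
\begin{equation*}
\alpha = \Big( \sum_{U \text{ admissible}} f_U \prod_{a \in U} W_a \Big)^2 \prod_{a \in S} W_a^{-1}.
\end{equation*}
For every place $p \neq w$ we have $|\sigma \alpha|_p = \| F(\sigma \mathbf{W}) \|_p^2$. At the place $w$, the formula \eqref{logs} gives
\begin{equation*}
\log |\sigma W_a|_w = \beta_\sigma \psi_a(\sigma) \zeta_a + O(1),
\end{equation*}
where $\beta_\sigma$ does not depend on $a$ and $|\beta_\sigma| \leq 2^{t-J} = 2^{1-j}$. Hence, by \eqref{admissible},
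\begin{align*}
\log |\sigma \alpha|_w & \leq 2 \max_{U \text{ admissible}} \sum_{a \in S} \Big( 1_U(a) - \frac12 \Big) \log |\sigma W_a|_w + O(nk) \\
& \leq 20 \cdot 2^{-j} H \sqrt{nk} + O(nk).
\end{align*}
The product formula for $\alpha$ and \eqref{small} now give $n \log \ell \ll 2^{-j} H \sqrt{nk} + nk$. Using \eqref{size}, we obtain
\begin{equation}
\label{toric bound}
H \gg 2^j (n/k)^{1/2} \log z \gg k^{-1} e^{-\kappa^2 k/2} 2^{(1-\kappa)k} \log z.
\end{equation}
For large $k$, both \eqref{abelian bound} and \eqref{toric bound} imply that $H \geq 2^{(1-3\kappa)k} \log z$. \qed

\section{Proofs of Theorems \ref{twists}, \ref{real} and \ref{imaginary}}

\subsection{Counting twists with a low point}

The three theorems will follow from the next lemma, in which we keep the notation of Section \ref{setting}.

\begin{lemma}
\label{count}
For every $\varepsilon > 0$, the set of squarefree $d > 1$ with $m(d) \leq (\log d)^{2-\varepsilon}$ is negligible.
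\end{lemma}

\begin{proof}
We may assume that $\varepsilon \leq 1/10$. Set $\kappa = \varepsilon/17$ and $\delta = \kappa^2/4$. Let $X$ be large, put $L = \log X$ and $\lambda = \log L$, and define $H$, $R$, $y$, $z$ by
\begin{equation*}
H = L^{2-\varepsilon}, \qquad \log R = L^{3/4}, \qquad \log y = L^{(1-8\kappa)/\log 4}, \qquad \log z = L^{1-4\kappa}.
\end{equation*}
Note that $\log y \leq L^{0.73}$. Let $\mathcal{B}$ be the set of squarefree $d \in (X/R,X]$ with $m(d) \leq H$. We assume that $\sum_{d \in \mathcal{B}} 1/d \geq L^{-\delta} \log R$, and we derive a contradiction.

We begin by removing atypical integers. Let $X/R \leq x \leq X$. By \eqref{mean value} with $f(p) = 2$, the number of squarefree $d \leq x$ with $\omega(d) > 2\lambda$ is $O(x L^{1 - \log 4})$. By \eqref{mean value} with $f(p) = 1$ for $p \leq z$ and $f(p) = 3/4$ for $p > z$, the number of squarefree $d \leq x$ having at most $3 \kappa \lambda$ prime factors greater than $z$ is
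\begin{equation*}
\ll x L^{-\kappa} (4/3)^{3 \kappa \lambda} \leq x L^{-\kappa/8}.
\end{equation*}
We remove both kinds of integers from $\mathcal{B}$. Since $\delta < \kappa/8$, a dyadic decomposition shows that we still have
\begin{equation}
\label{dense}
\sum_{d \in \mathcal{B}} \frac1d \gg L^{-\delta} \log R.
\end{equation}

Let $\mathcal{P}$ be the set of primes $p \leq y$ not in $\Sigma$. Write each $d \in \mathcal{B}$ as $d = ar$, where $a$ is the product of the prime factors of $d$ lying in $\mathcal{P}$. We have $a \leq y^{2\lambda} \leq R$. So $r$ belongs to the set $\mathcal{R}$ of squarefree integers in $(X/R^2,X]$ with no prime factor in $\mathcal{P}$. Another application of \eqref{mean value} gives
\begin{equation}
\label{rough}
\sum_{r \in \mathcal{R}} \frac1r \ll \frac{\log R}{\log y}.
\end{equation}

Next we choose $q$. Form a random product $q$ by including each $p \in \mathcal{P}$ independently with probability $2/(p+1)$, and then pick a divisor of $q$ uniformly at random. Each $p \in \mathcal{P}$ occurs in this divisor independently with probability $1/(p+1)$. So the divisor equals a given product $a$ of distinct primes of $\mathcal{P}$ with probability
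\begin{equation*}
\frac1a \prod_{p \in \mathcal{P}} \Big( 1 + \frac1p \Big)^{-1} \gg \frac1{a \log y}.
\end{equation*}
Let $\varrho(q,r)$ be the proportion of the divisors $a$ of $q$ for which $ar \in \mathcal{B}$. By \eqref{dense}, the inequality
\begin{equation}
\label{average}
\sum_{r \in \mathcal{R}} \frac{\varrho(q,r)}{r} \gg L^{-\delta} \frac{\log R}{\log y}
\end{equation}
holds on average over $q$. The random variable $k = \omega(q)$ has mean $(1-8\kappa) \lambda / \log 2 + O(1)$. By \eqref{Chernoff}, we have
\begin{equation}
\label{k}
L^{1-9\kappa} \leq 2^k \leq L^{1-7\kappa}
\end{equation}
except with probability $O(L^{-\kappa^2/3}) = o(L^{-\delta})$. In view of \eqref{rough}, we can therefore fix an integer $q$ satisfying both \eqref{average} and \eqref{k}. In particular $\lambda \leq k \leq 1.45 \lambda$, and so $e^{-\kappa^2 k} = o(L^{-\delta})$. Let $\mathcal{R}'$ be the set of $r \in \mathcal{R}$ with $\varrho(q,r) \geq e^{-\kappa^2 k}$. Since the right side of \eqref{average} tends to infinity with $X$, it follows from \eqref{rough} and \eqref{average} that
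\begin{equation}
\label{popular}
\sum_{r \in \mathcal{R}'} \frac1r \geq 1.
\end{equation}

It remains to choose $d_0$ and $\mathcal{F}$. Let $t = \lfloor 2\kappa k \rfloor + 6$, so that $t + 1 \leq 3 \kappa \lambda$. Every $r \in \mathcal{R}'$ comes from an element $ar$ of $\mathcal{B}$. It can therefore be written as $r = d_0 b_1 \cdots b_t$, where the $b_i$ are primes in $(z,X]$, and where $d_0$ has at most $2k$ prime factors, at least one of which exceeds $z$. Let $V = \sum_{z < p \leq X} 1/p$, so that $1 \leq V \leq \lambda$, and let $\mu$ give mass $1/(pV)$ to each prime $p \in (z,X]$. For $d_0 \leq X$ as above, let $\mathcal{F}(d_0)$ be the set of $t$-tuples of such primes with $d_0 b_1 \cdots b_t \in \mathcal{R}'$. By \eqref{popular},
\begin{equation*}
V^t \sum_{d_0} \frac{\mu^t(\mathcal{F}(d_0))}{d_0} \geq 1.
\end{equation*}
Hence there is a $d_0$ with $\mu^t(\mathcal{F}(d_0)) \geq (2 L \lambda^t)^{-1} \geq \exp(-2^k)$.

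By \eqref{k}, we have $H \leq 8^k$ and $2^{(1+3\kappa)k} \leq L^{1-4\kappa} = \log z$. All the hypotheses of Proposition \ref{main} are now satisfied, and we obtain
\begin{equation*}
L^{2-17\kappa} = H \geq L^{(1-3\kappa)(1-9\kappa)} L^{1-4\kappa} \geq L^{2-16\kappa}.
\end{equation*}
This is the required contradiction.
\end{proof}

Since $\varepsilon$ is arbitrary, the lemma remains true for the condition $m(d) \leq C (\log d)^{2-\varepsilon}$, where $C$ is any constant.

\subsection{Proof of Theorem \ref{twists}}

We may assume that $\mathcal{A}$ is non-zero. Replacing the line bundle by a power multiplies all canonical heights by a constant, so we may also assume that it is very ample. Take $G = \mathcal{A}$ and $\nu = 1$. The twist of $\mathcal{A}$ by $d$ becomes isomorphic to $\mathcal{A}$ over $\Q(\sqrt{d})$. This isomorphism preserves canonical heights and identifies the rational points of the twist with $M_d$. Thus $\log \eta_d(\mathcal{A}) = m(d)$, and the theorem follows from Lemma \ref{count}. \qed

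\subsection{Proofs of Theorems \ref{real} and \ref{imaginary}}

For Theorem \ref{real}, take $G = \mathbb{G}_m$, $\nu = 1$ and $w = \infty$. The unit $\varepsilon_d^2$ has norm $1$, so it is a non-torsion element of $M_d$. Its height is $\log \varepsilon_d$. Hence $m(d) \leq \log \varepsilon_d$, and Lemma \ref{count} applies.

For Theorem \ref{imaginary}, take $G = \mathbb{G}_m$, $\nu = -1$ and $w = p$. Suppose that $p$ splits in $\Q(\sqrt{-d})$ as $\mathfrak{p} \overline{\mathfrak{p}}$, and that $\mathfrak{p}^g = (\alpha)$ with $g \geq 1$. Then $\alpha/\overline{\alpha}$ is a non-torsion element of $M_d$, of height $(g/2) \log p$. The first assertion thus follows from Lemma \ref{count}.

For the second assertion, fix $p_0 \geq 3$ and apply the first one to every odd prime $p \leq p_0$. Apart from a negligible set, the squarefree $d$ for which the exponent is at most $(\log d)^{2-\varepsilon}$ are such that $-d$ is not a non-zero square modulo any of these primes. They therefore have upper logarithmic density at most
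\begin{equation*}
\prod_{3 \leq p \leq p_0} \frac{p+1}{2p},
\end{equation*}
which tends to $0$ as $p_0 \to \infty$. \qed

\begin{thebibliography}{Hoo84}

\bibitem[BG06]{BG06}
E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, New Mathematical Monographs, vol. 4, Cambridge University Press, 2006.

\bibitem[BK72]{BK72}
D. W. Boyd and H. Kisilevsky, \emph{On the exponent of the ideal class groups of complex quadratic fields}, Proc. Amer. Math. Soc. \textbf{31} (1972), 433--436.

\bibitem[Dia26]{Dia26}
Y. Diao, \emph{On the average of class numbers of indefinite binary quadratic forms}, arXiv:2610.28001.

\bibitem[Erd64]{Erd64}
P. Erd\H{o}s, \emph{On extremal problems of graphs and generalized graphs}, Israel J. Math. \textbf{2} (1964), 183--190.

\bibitem[FJ13]{FJ13}
\'E. Fouvry and F. Jouve, \emph{Size of regulators and consecutive square-free numbers}, Math. Z. \textbf{273} (2013), 869--882.

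\bibitem[HT88]{HT88}
R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge Tracts in Mathematics, vol. 90, Cambridge University Press, 1988.

\bibitem[Hoe63]{Hoe63}
W. Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. \textbf{58} (1963), 13--30.

\bibitem[Hoo84]{Hoo84}
C. Hooley, \emph{On the Pellian equation and the class number of indefinite binary quadratic forms}, J. Reine Angew. Math. \textbf{353} (1984), 98--131.

\bibitem[LB16]{LB16}
P. Le Boudec, \emph{Height of rational points on quadratic twists of a given elliptic curve}, Bull. Lond. Math. Soc. \textbf{48} (2016), 99--108.

\bibitem[LB18]{LB18}
P. Le Boudec, \emph{Height of rational points on congruent number elliptic curves}, arXiv:1802.07136.

\bibitem[Ope26]{Ope26}
OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint, 2026, \texttt{github.com/openai/math}.

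\bibitem[Pap95]{Pap95}
F. Pappalardi, \emph{On the exponent of the ideal class group of $\Q(\sqrt{-d})$}, Proc. Amer. Math. Soc. \textbf{123} (1995), 663--671.

\bibitem[Pet20]{Pet20}
J. Petit, \emph{On the number of quadratic twists with a rational point of almost minimal height}, arXiv:2004.02500.

\bibitem[Reu12]{Reu12}
T. Reuss, \emph{Pairs of $k$-free numbers, consecutive square-full numbers}, arXiv:1212.3150.

\bibitem[Rot55]{Rot55}
K. F. Roth, \emph{Rational approximations to algebraic numbers}, Mathematika \textbf{2} (1955), 1--20.

\bibitem[Sil84]{Sil84}
J. H. Silverman, \emph{Lower bounds for height functions}, Duke Math. J. \textbf{51} (1984), 395--403.

\bibitem[Smi17]{Smi17}
A. Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.

\bibitem[Smi25]{Smi25}
A. Smith, \emph{The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, arXiv:2503.17619.

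\bibitem[Tia14]{Tia14}
Y. Tian, \emph{Congruent numbers and Heegner points}, Camb. J. Math. \textbf{2} (2014), 117--161.

\bibitem[Wei73]{Wei73}
P. J. Weinberger, \emph{Exponents of the class groups of complex quadratic fields}, Acta Arith. \textbf{22} (1973), 117--124.

\end{thebibliography}

\end{document}
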